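# Online Rounding Against an Adaptive Adversary via Reweighted Error Feedback

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the rounding of a real vector whose coordinates arrive one at a time. Each must be replaced at once by an integer, and a known set of linear statistics must be preserved. Offline, the error is at most the hereditary discrepancy. Online, an adaptive adversary forces polynomial error on every deterministic rule that rounds up or down. We show that this barrier disappears once a coordinate may move by slightly more than one. For every matrix with at most $N$ rows and columns, we give a deterministic algorithm whose error is $O(\log N)$ times the hereditary discrepancy when the arrival order is known. This factor is optimal, even for randomized algorithms. When the adversary also chooses the order, the factor is $O(\log^{3/2}N)$. In particular, a solution of a totally unimodular system in $n$ variables, such as a network flow, can be rounded online with every equation preserved exactly. For a known order, the optimal worst-case displacement is $\Theta(\log n)$.

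## 1 Introduction

A rounding algorithm replaces $x\in\mathbb R^n$ by $q\in\mathbb Z^n$ while keeping the error

$$\|A(q-x)\|_\infty \tag{1}$$

small, where the rows of $A\in\mathbb R^{m\times n}$ are the statistics of interest. If all of $x$ is available, the error can be made at most the hereditary discrepancy $\operatorname{herdisc}(A)$ (Lovász et al., 1986). If $x$ solves a totally unimodular (TU) system $Mx=b$ with $b$ integral, one can even keep $Mq=b$ while moving each coordinate by less than one (Hoffman & Kruskal, 1956). We study what remains of these facts when $q_j$ must be fixed as soon as $x_j$ arrives.

**Online Balancing and the Adaptivity Barrier.** An adversary who sees earlier decisions can force large imbalance in online vector balancing (Spencer, 1977). This holds even for edge orientation, where the matrix is TU (Ajtai et al., 1998). Polylogarithmic bounds were obtained by Alweiss et al. (2021) and sharpened by Kulkarni et al. (2024). Their algorithms are randomized, need the input to be fixed in advance, and do not preserve equations exactly.

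**Error Feedback.** Sequential quantizers pass each rounding error on to later coordinates, so a coordinate may move by more than one. Examples are the nearest-plane algorithm (Babai, 1986), noise shaping (Chou et al., 2015), and the GPTQ method for neural networks (Frantar et al., 2023). Zhang et al. (2025) prove entrywise bounds for a stochastic variant of GPTQ. The least-squares feedback of Babai and GPTQ can have polynomial error on matrices of hereditary discrepancy one (Section 4). For TU systems, routing each error along an arbitrary circuit gives only the displacement bound $O(n)$.

This leaves the question: *can a deterministic online algorithm compete with offline rounding on every matrix, and at what cost?* We know of no earlier statement or solution of it in this generality. We determine the worst-case cost up to a constant for a known arrival order, and up to a factor $O(\sqrt{\log N})$ for an unknown one.

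**Algorithm and Analysis Approach.** Our algorithm, reweighted error feedback (REF), keeps a vector $d\in\mathbb R^n$ of planned displacements, initially zero. When $x_j$ arrives it performs

$$
\begin{aligned}
&\text{Round:} && y_j=x_j+d_j,\qquad q_j\in\{\lfloor y_j\rfloor,\lceil y_j\rceil\},\qquad \xi_j=q_j-y_j,\\
&\text{Update:} && d\leftarrow d+\xi_j\lambda_j .
\end{aligned}\tag{2}
$$

The feedback vector $\lambda_j$ equals one at coordinate $j$ and vanishes on the coordinates that arrived earlier. Hence $d=q-x$ at the end, and $A(q-x)=\sum_j\xi_jA\lambda_j$. We choose $\lambda_j$ so that no row receives too much noise, and $q_j$ by minimizing an exponential potential. One determinant inequality bounds the total noise for every order and every weighting of the rows.

**Our Contributions.**

**1.** For a known order, we characterize the optimal online error of every matrix, up to $O(\sqrt{\log m})$, by a convex program.

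**2.** For $m,n\le N$, we achieve error $O(\log N)\operatorname{herdisc}(A)$ for a known order and $O(\log^{3/2}N)\operatorname{herdisc}(A)$ for an unknown order. The first factor is optimal.

**3.** We round solutions of TU systems online with all equations preserved. The displacement is $O(\log n)$ for a known order, which is optimal, and $O(\log^{3/2}n)$ otherwise.

**4.** We locate the adaptivity barrier exactly. Displacement at most $1$ forces polynomial error, while displacement $1+\varepsilon$ allows a polylogarithmic factor.

## 2 Preliminaries and Model Setup

### 2.1 Basic Notations and Definitions

The matrix $A\ne0$ has columns $a_1,\dots,a_n$, indexed in arrival order, and rank $r$. We write $H_r=\sum_{k\le r}1/k$ and $\|v\|_w^2=\sum_iw_iv_i^2$ for $w\in\mathbb R^m_{\ge0}$. A matrix is TU if all its minors lie in $\{0,\pm1\}$. We use three standard quantities.

- $\operatorname{herdisc}(A)$ is the maximum over column sets $S$ of $\min_{\chi\in\{\pm1\}^S}\|A_S\chi\|_\infty$.
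- $\operatorname{detlb}(A)$ is the maximum of $|\det B|^{1/k}$ over all $k$ and all $k\times k$ submatrices $B$. It is at most $2\operatorname{herdisc}(A)$ (Lovász et al., 1986).
- $\gamma_2(A)$ is the least $\gamma$ such that $A=BC$, where the rows of $B$ have Euclidean norm at most $\gamma$ and the columns of $C$ have norm at most one. It is $O(\log 2m)\operatorname{herdisc}(A)$ (Matoušek et al., 2020).

The vectors $\lambda_j$ in (2) are the columns of a lower triangular matrix $L$ with unit diagonal. Minimizing over all such $L$, define the *feedback radius*

$$\rho(A)=\min_L\ \max_i\ \|(AL)_{i,\cdot}\|_2 .\tag{3}$$

This is a second-order cone program. The minimum is attained, since it minimizes a norm over the affine space $\{AL\}$. Let $\rho^*(A)$ be the maximum of $\rho$ over all column orders. Finally, put

$$R_j(w)=\min\{\|v\|_w^2:\ v\in a_j+\operatorname{span}(a_{j+1},\dots,a_n)\}.\tag{4}$$

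### 2.2 REF: Key Assumptions and Discussions

**Assumptions:**

- **(A1)** The matrix is known in advance.
- **(A2)** When $x_j$ is revealed, $q_j\in\mathbb Z$ is chosen irrevocably.
- **(A3)** The arrival order is known in advance.

Where stated, we replace (A3) by the weaker assumption

- **(A3′)** Each index is revealed only together with its value.

**Discussions on Assumptions:** Our algorithms are deterministic and their guarantees hold for every input. They therefore hold against an adversary who chooses values, and under (A3′) also indices, after seeing all earlier outputs. We call $\|q-x\|_\infty$ the *displacement*. We impose no sign or capacity constraints on $q$, so a bound on a coordinate is guaranteed to survive only if $x$ satisfies it with a margin equal to the displacement.

## 3 Worst-Case Analysis of the REF Algorithm

**Characterization of the Online Error:** We begin with the dual of (3). The next three results are proved in Appendix B, using two rounding lemmas from Appendix A.

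**Lemma 3.1.** $\rho(A)^2=\max\{\sum_jR_j(w):\ w\ge0,\ \sum_iw_i=1\}$.

**Theorem 3.2.** *Under (A3), REF achieves, for every $x$,*

$$\|A(q-x)\|_\infty\le\rho(A)\sqrt{\tfrac12\ln(2m)} .$$

*Every deterministic online algorithm has error at least $\rho(A)/2$ on some input. Every randomized one has expected error at least $\rho(A)/4$ on some fixed input.*

Without the order, we cannot solve (3) in advance. We instead learn the row weights during the run and only ever increase them.

**Theorem 3.3.** *Under (A3′), REF achieves $\|A(q-x)\|_\infty\le\rho^*(A)\ln(32m^2)$ for every $x$ and every order.*

**Comparison with Offline Rounding:** The following estimate, proved in Appendix C, holds for all orders at once. Related determinant estimates for offline discrepancy are due to Matoušek (2013) and Jiang & Reis (2022).

**Proposition 3.4.** *For every column order and every $w\ge0$,*

$$\sum_jR_j(w)\le eH_r\operatorname{detlb}(A)^2\sum_iw_i .$$

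*Consequently $\rho^*(A)\le\sqrt{eH_r}\,\operatorname{detlb}(A)$.*

Combining this with Theorems 3.2 and 3.3 and $\operatorname{detlb}\le2\operatorname{herdisc}$ gives our main bound.

**Corollary 3.5.** *REF has error at most*

$$\sqrt{2eH_r\ln(2m)}\ \operatorname{herdisc}(A)\ \text{ under (A3)},\qquad 2\sqrt{eH_r}\,\ln(32m^2)\operatorname{herdisc}(A)\ \text{ under (A3′)}.$$

The displacement can be controlled at the same time. Appending the rows of $\operatorname{detlb}(A)\,I_n$ leaves $\operatorname{detlb}$ unchanged, by expansion along those rows. For $m,n\le N$, the error bounds then keep their order, and the displacement is $O(\log N)$ and $O(\log^{3/2}N)$, respectively.

**Exact Constraints and Optimality:** The next theorem is proved in Appendix D.

**Theorem 3.6.** *(a) Let $M$ be TU with $n$ columns, let $b$ be integral, and let a solution of $Mx=b$ be revealed online. REF outputs $q\in\mathbb Z^n$ with $Mq=b$ and displacement at most*

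$$\sqrt{\tfrac e2H_n\ln(2n)}\ \text{ under (A3)},\qquad \sqrt{eH_n}\,\ln(32n^2)\ \text{ under (A3′)}.$$

*(b) For $N=2^\ell\ge2$ there is a TU matrix $P\in\{0,1\}^{N\times(N-1)}$ with a fixed column order on which every deterministic online algorithm has error at least $\ell/4$ for some input. Every randomized one has expected error at least $\ell/8$ for some fixed input. The same bounds hold for the displacement in (a) with $M=[P\mid -I]$ and $b=0$.*

TU matrices have hereditary discrepancy at most one. Part (b) therefore shows that the factor $O(\log N)$ in Corollary 3.5 is optimal. Since $\rho(P)=O(\sqrt\ell)$, the factor $\sqrt{\log m}$ in Theorem 3.2 is also necessary.

**The Displacement Threshold:** Our last result is proved in Appendix E.

**Theorem 3.7.** *Assume (A3).*

*(a) For each $N\ge2$ there is a TU matrix with $N$ rows and at most $N^5$ columns on which every deterministic algorithm with displacement at most $1$ has error at least $N/9$ for some input.*

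*(b) For every $A$ and $0<\varepsilon\le1/2$, REF achieves displacement less than $1+\varepsilon$ and error at most*

$$\frac{\gamma_2(A)}{2\varepsilon}\sqrt{\ln(4m)\ln(4n)} .$$

## 4 Comparison with Least-Squares Feedback

Reweighting the rows is essential. Let $A$ consist of one all-ones row and $n$ copies of each row of $I_n$. This matrix is TU, so REF has error $O(\log n)$.

Least-squares feedback chooses $\lambda_j$ to minimize $\|A\lambda_j\|_2$. With $k=n-j$, symmetry makes its $k$ later entries equal to the minimizer $t$ of $n(1+kt^2)+(1+kt)^2$, namely $t=-1/(n+k)$. The first entry of $A\lambda_j$ is then $n/(n+k)\ge1/2$.

With nearest-integer rounding, the adversary makes every $\xi_j$ equal to $1/4$ and forces error at least $n/8$. With unbiased stochastic rounding and independent uniform inputs in $[0,1]$, the $\xi_j$ are martingale differences of variance $1/6$. The root mean square error is then at least $\sqrt{n/24}$.

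## 5 Conclusion

With a known matrix and arrival order, deterministic online rounding costs a logarithmic factor over hereditary discrepancy, and this is optimal. For an adversarial order we do not determine the exact cost. It lies between $\log N$ and $\log^{3/2}N$, up to constants. We also do not know the optimal dependence on $\varepsilon$ in Theorem 3.7(b).

## A Two Rounding Lemmas

Round a real $y$ to its floor or ceiling without bias, and let $\xi$ be the error. Then $\xi$ has mean zero and lies in an interval of length at most one. Hoeffding's lemma gives $\mathbb Ee^{s\xi}\le e^{s^2/8}$, so

$$\mathbb E\cosh(u+s\xi)\le e^{s^2/8}\cosh u .\tag{5}$$

In both lemmas, the numbers $y_t$ arrive online and may depend on earlier decisions. We choose $q_t\in\{\lfloor y_t\rfloor,\lceil y_t\rceil\}$ and put $\xi_t=q_t-y_t$. The first lemma is the method of pessimistic estimators (Spencer, 1977; Raghavan, 1988).

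**Lemma A.1.** *Let $V$ be a known matrix whose $i$th row has norm at most $\sigma_i>0$. Let $p_i>0$ satisfy $\sum_ip_i\le1$. A deterministic rule ensures $|(V\xi)_i|\le b_i:=\sigma_i\sqrt{\ln(2/p_i)/2}$ for all $i$.*

*Proof.* Put $\eta_i=4b_i/\sigma_i^2$ and

$$\Phi_t=\sum_i2\cosh\Big(\eta_i\sum_{j\le t}V_{ij}\xi_j\Big)\exp\Big(-\eta_ib_i+\frac{\eta_i^2}8\sum_{j>t}V_{ij}^2\Big).$$

Then $\Phi_0\le\sum_i2e^{-2b_i^2/\sigma_i^2}=\sum_ip_i\le1$. By (5), unbiased rounding of $y_t$ gives $\mathbb E\Phi_t\le\Phi_{t-1}$. Choosing the $q_t$ that minimizes $\Phi_t$ therefore keeps $\Phi_t\le1$. At the end, $\exp(\eta_i|(V\xi)_i|-\eta_ib_i)\le1$ for each $i$. ∎

In the second lemma the vectors are not known in advance. Its potential tracks running maxima, in the spirit of pathwise Doob inequalities (Acciaio et al., 2013).

**Lemma A.2.** *Let $\Gamma>0$ be known. With each $y_t$, a nonempty affine subspace $\mathcal A_t\subset\mathbb R^m$ is revealed. Put $R_t(w)=\min_{v\in\mathcal A_t}\|v\|_w^2$, and suppose that*

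$$\sum_tR_t(w)\le\Gamma^2\sum_iw_i\qquad\text{for all }w\ge0.\tag{6}$$

*Then a deterministic online choice of $v_t\in\mathcal A_t$ and $q_t$ ensures $\|\sum_t\xi_tv_t\|_\infty\le\Gamma\ln(32m^2)$.*

*Proof.* Let $\eta=1/(2\Gamma)$ and let $S$ be the running sum of the $\xi_tv_t$. Start with all $w_i=1$. Between arrivals we maintain $\cosh(2\eta S_i)\le w_i^2$. Define

$$\Psi=\sum_i\Big(w_i+\frac{\cosh(2\eta S_i)}{w_i}\Big),$$

which is initially $2m$. Each arrival is handled in three steps.

*Step 1: choose the vector.* Let $w'$ maximize $h(u)=\eta^2R_t(u)-\sum_iu_i$ over $u\ge w$. A maximizer exists, because $h$ is continuous there and (6) gives $h(u)\le-\frac34\sum_iu_i$.

For positive $u$, the minimizer $v(u)$ defining $R_t(u)$ is unique and smooth in $u$, and $\partial R_t/\partial u_i=v_i(u)^2$. Set $v_t=v(w')$. Increasing a coordinate of $w'$ cannot increase $h$, so

$$\eta^2v_{t,i}^2\le1\quad\text{for all }i.$$

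Also, $h(w')\ge h(w)$ gives $\sum_i(w_i'-w_i)\le\eta^2R_t(w')$. Replacing $w$ by $w'$ thus raises $\Psi$ by at most $\eta^2R_t(w')$.

*Step 2: round.* Choose $q_t$ to minimize $\Psi$ after adding $\xi_tv_t$ to $S$. By (5), and $e^z-1\le2z$ on $[0,1]$, the increase is at most

$$\sum_i\frac{\cosh(2\eta S_i)}{w_i'}\big(e^{\eta^2v_{t,i}^2/2}-1\big)\le\eta^2\sum_iw_i'v_{t,i}^2=\eta^2R_t(w').$$

*Step 3: restore the invariant.* With the updated $S$, set $w_i=\max\{w_i',\sqrt{\cosh(2\eta S_i)}\}$. This does not raise $\Psi$, since $u+c/u$ decreases on $(0,\sqrt c]$.

Let $\bar w$ be the final weights and $W=\sum_i\bar w_i$. The weights never decrease, and each $R_t$ is nondecreasing in them. Applying (6) to $\bar w$ gives

$$W\le\Psi_{\rm final}\le2m+2\eta^2\sum_tR_t(\bar w)\le2m+W/2 .$$

Hence $W\le4m$, and $e^{2\eta|S_i|}\le2\cosh(2\eta S_i)\le2\bar w_i^2\le32m^2$. ∎

## B Proofs of Lemma 3.1 and Theorems 3.2 and 3.3

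### B.1 Proof of Lemma 3.1

The function $\sum_iw_i\|V_{i,\cdot}\|_2^2$ is convex and continuous in $V\in\{AL\}$, and linear in $w$ on the compact probability simplex. By the minimax theorem (Sion, 1958),

$$\rho(A)^2=\max_w\ \inf_L\ \sum_j\|A\lambda_j\|_w^2 .$$

The columns $A\lambda_j$ range independently over the affine spaces in (4). The infimum is therefore $\sum_jR_j(w)$. ∎

### B.2 Proof of Theorem 3.2

For the upper bound, run (2) with a minimizer $L$ of (3). Apply Lemma A.1 with $V=AL$, $\sigma_i=\rho(A)$ and $p_i=1/m$.

For the lower bounds, take a maximizer $w$ in Lemma 3.1 and write $R_j=R_j(w)$. Let $\tilde a_j=\operatorname{diag}(w)^{1/2}a_j$, and let $u_j$ be the component of $\tilde a_j$ orthogonal to $\tilde a_{j+1},\dots,\tilde a_n$. The $u_j$ are pairwise orthogonal, with $\|u_j\|_2^2=R_j$.

Put $d=q-x$. If $R_j>0$, then

$$\Big\langle\sum_kd_k\tilde a_k,\ u_j\Big\rangle=R_j(d_j+\theta_j),$$

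where $\theta_j$ depends only on $d_1,\dots,d_{j-1}$. Set $\theta_j=0$ if $R_j=0$. Since $q_j$ is an integer, $|d_j+\theta_j|\ge\delta_j:=\operatorname{dist}(x_j-\theta_j,\mathbb Z)$. Bessel's inequality gives

$$\|Ad\|_\infty\ge\|Ad\|_w\ge\Big(\sum_jR_j\delta_j^2\Big)^{1/2}.$$

Against a deterministic algorithm, choose each $x_j$ so that $\delta_j=1/2$. This gives error at least $\rho(A)/2$.

Against a randomized algorithm, take independent uniform $x_j\in[0,1]$. Then $x_j$ is independent of $\theta_j$, so $\mathbb E\delta_j=1/4$. Convexity of the Euclidean norm gives $\mathbb E\|Ad\|_\infty\ge\rho(A)/4$, and some fixed $x$ attains at least this average. ∎

### B.3 Proof of Theorem 3.3

When column $j$ arrives, let $\mathcal A_j$ be $a_j$ plus the span of the columns that have not yet arrived. This space is known without knowing their order. Lemma 3.1, applied to the realized order, gives (6) with $\Gamma=\rho^*(A)$. Use Lemma A.2 to choose $v_j$ and $q_j$, and use in (2) any admissible $\lambda_j$ with $A\lambda_j=v_j$. ∎

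## C Proof of Proposition 3.4

Let $D=\operatorname{detlb}(A)$, $W=\sum_iw_i$ and $\tilde A=\operatorname{diag}(w)^{1/2}A$. Exactly $\operatorname{rank}\tilde A\le r$ of the numbers $R_j(w)$ are nonzero. Let $S$ index the $k$ largest of these, and let $R_{(k)}$ be the $k$th largest.

For $j\in S$, the number $R_j(w)$ is at most the squared distance from column $j$ of $\tilde A$ to the span of the later columns *in $S$*. The product of these squared distances is $\det(\tilde A_S^T\tilde A_S)$. By Cauchy–Binet,

$$R_{(k)}^k\le\sum_{|T|=k}\det(A_{T,S})^2\prod_{i\in T}w_i\le\frac{D^{2k}W^k}{k!}\le\Big(\frac{eD^2W}k\Big)^k .$$

Take $k$th roots and sum over $k$. The bound on $\rho^*$ follows from Lemma 3.1. ∎

## D Proof of Theorem 3.6

### D.1 Upper Bounds

Delete dependent rows of $M$ and index its columns in the realized order. Call $j$ *free* if column $j$ lies in the span of the later columns, and *basic* otherwise. The basic columns form an invertible matrix $M_B$. By total unimodularity, $M_B^{-1}$ is integral and $M_B^{-1}M$ is TU (Schrijver, 1986, Chapter 19).

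For free $j$, let $a_j\in\ker M$ have coordinate $j$ equal to one and all other free coordinates zero. Column $j$ of $M$ is spanned by later basic columns, so $a_j$ vanishes on coordinates before $j$. The matrix $A=(a_j)_{j\text{ free}}$ has $n$ rows. It is TU, because it consists of an identity matrix and a submatrix of $-M_B^{-1}M$.

Let $z^0\in\mathbb Z^n$ be the solution whose free coordinates vanish. Every solution of $Mz=b$ satisfies

$$z=z^0+\sum_{k\text{ free}}z_ka_k .\tag{7}$$

Thus a basic coordinate of a solution is an integer whenever all earlier coordinates are integers. If there are no free columns, $x$ is already integral.

Run (2) with feedback vectors in $\ker M$. Then $x+d$ always solves the system, and its processed coordinates are integers. At a basic coordinate, (7) shows that $y_j$ is an integer, so we output it and use no feedback.

At a free coordinate, the admissible feedback vectors form the space

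$$\mathcal A_j=\{v\in\ker M:\ v_j=1,\ v_k=0\text{ for }k<j\}=a_j+\operatorname{span}\{a_k:\ k>j\text{ free}\}.$$

Both this space and whether $j$ is free depend only on $j$ and the set of earlier indices. At the end, $q=x+d$ solves the system and $q-x=\sum_j\xi_j\lambda_j$.

Under (A3), apply the upper bound of Theorem 3.2 and Proposition 3.4 to $A$. Under (A3′), apply Lemma A.2 with $m=n$ and $\Gamma=\sqrt{eH_n}$. Its hypothesis (6) is Proposition 3.4 for $A$. ∎

### D.2 Lower Bounds

Let $P_{ip}=1$ if $i\le p$, and $0$ otherwise, for $1\le i\le N$ and $1\le p<N$. The ones in each column are consecutive, so $P$ is TU. Order the columns by nondecreasing 2-adic valuation of $p$. We use a recursion on oscillations of the kind used by Schmidt (1972).

Put $d=q-x$ and $f=Pd$, so that $f(p)-f(p+1)=d_p$. For an interval $I$ of rows, let

$$o(I)=\max_If-\min_If,\qquad c(I)=\tfrac12\big(\max_If+\min_If\big).$$

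Take a dyadic interval $I=(a,a+2^s]$, with $2^s\mid a$ and $s\ge1$. Let $I',I''$ be its halves and $p=a+2^{s-1}$. Comparing the maximum on one half with the minimum on the other gives

$$o(I)\ge\tfrac12\big(o(I')+o(I'')\big)+|c(I')-c(I'')|.\tag{8}$$

Moreover,

$$c(I')-c(I'')=d_p+\theta_p,\qquad\theta_p=\big(c(I')-f(p)\big)+\big(f(p+1)-c(I'')\big).$$

The number $\theta_p$ depends only on differences of $f$ within each half. These involve columns of valuation less than $s-1$, which arrive before $p$. The last term of (8) is therefore at least $\operatorname{dist}(x_p-\theta_p,\mathbb Z)$, with $\theta_p$ fixed before $x_p$ is chosen.

Against a deterministic algorithm, make this distance $1/2$ for every $p$. Induction in (8) gives $o(\{1,\dots,N\})\ge\ell/2$. With independent uniform inputs the distance has mean $1/4$, so the expected oscillation is at least $\ell/4$. Since $\|f\|_\infty$ is at least half the oscillation, both error bounds follow.

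For $M=[P\mid-I]$, reveal the columns of $P$ first. Exact feasibility makes the displacement of the last $N$ coordinates equal to $f$. ∎

## E Proof of Theorem 3.7

### E.1 Displacement at Most One

We adapt the edge-orientation argument of Ajtai et al. (1998) to a fixed column sequence. The columns come in $N^3$ rounds. Each round lists all vectors $\mathbf e_u-\mathbf e_v\in\mathbb R^N$ with $u<v$. This is the incidence matrix of a directed multigraph, so it is TU.

Let $\delta=1/(72n)$. The adversary keeps nominal values $\bar x_j\in\{0,\frac12\}$ and the running sum $s=\sum_k(q_k-\bar x_k)a_k\in(\frac12\mathbb Z)^N$.

- If $\langle s,a_j\rangle=0$, it plays $x_j=\bar x_j=\frac12$. Then $q_j\in\{0,1\}$, and $\|s\|_2^2$ rises by $\frac12$.
- Otherwise let $\sigma$ be the sign of $\langle s,a_j\rangle$. It plays $x_j=\sigma\delta$ and sets $\bar x_j=0$. Then $q_j\in\{0,\sigma\}$, so either $s$ is unchanged or $\|s\|_2^2$ rises by at least $2$.

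Thus $\|s\|_2^2$ never decreases. If $s$ changes in every round, then finally $\|s\|_2^2\ge N^3/2$. Otherwise, during a round without change, the coordinates of $s$ are distinct multiples of $\frac12$. In that round,

$$\|s\|_2^2\ge\frac1N\sum_{u<v}(s_u-s_v)^2\ge\frac{N(N^2-1)}{48}\ge\frac{N^3}{64}.$$

In both cases $\|s\|_\infty\ge N/8$ at the end. The true error is at least $N/8-n\delta\ge N/9$. ∎

### E.2 Displacement $1+\varepsilon$

Write $A=BC$ as in the definition of $\gamma=\gamma_2(A)$, and let $c_j$ be the columns of $C$. Set $\kappa=2\varepsilon^2/\ln(4n)\le1$. We use the linear drift of the self-balancing walk of Alweiss et al. (2021) as feedback:

$$s_0=0,\qquad d_j=\xi_j-\kappa\langle c_j,s_{j-1}\rangle,\qquad s_j=s_{j-1}+d_jc_j .$$

This defines $d=L\xi$, with $L$ lower triangular and of unit diagonal.

Write $s_j=G_j\xi$. We claim that $G_jG_j^T\preceq I/\kappa$. This holds for $j=0$. Since $s_{j-1}$ does not involve $\xi_j$, induction gives

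$$
\begin{aligned}
G_jG_j^T&=(I-\kappa c_jc_j^T)\,G_{j-1}G_{j-1}^T\,(I-\kappa c_jc_j^T)+c_jc_j^T\\
&\preceq I/\kappa-(1-\kappa\|c_j\|_2^2)\,c_jc_j^T\ \preceq\ I/\kappa .
\end{aligned}
$$

Hence the rows of $AL=BG_n$ have norm at most $\gamma/\sqrt\kappa$. Row $j$ of $L-I$ is $-\kappa c_j^TG_{j-1}$, which has norm at most $\sqrt\kappa$.

Apply Lemma A.1 to the rows of both matrices, with $p_i=1/(2m)$ for $AL$ and $p_i=1/(2n)$ for $L-I$. We obtain

$$\|d-\xi\|_\infty\le\sqrt{\kappa\ln(4n)/2}=\varepsilon,\qquad\|Ad\|_\infty\le\gamma\sqrt{\frac{\ln(4m)}{2\kappa}}=\frac\gamma{2\varepsilon}\sqrt{\ln(4m)\ln(4n)} .$$

Since $|\xi_j|<1$, the displacement is less than $1+\varepsilon$. ∎
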